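\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\newtheorem*{conj}{Conjecture}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{thmD}{Theorem D}
\newtheorem*{thmE}{Theorem E}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\def\cl{\textnormal{cl}}
\def\scl{\textnormal{scl}}
\def\tr{\textnormal{tr}}
\def\H{\mathbb H}
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\Q{\mathbb Q}
\def\C{\mathbb C}
\def\B{\mathcal B}
\def\G{\mathbf G}

\begin{document}

\title{Stable length in arithmetic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
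We prove Calegari's conjecture that stable commutator length has a uniform
positive lower bound on the closed geodesics of arithmetic hyperbolic
$n$-manifolds. The proof does not assume Lehmer's conjecture. If the field of
definition has degree at least $Cn^2(\log n)^2$, then every nontrivial element
has stable commutator length at least $1/2$, which is optimal. For closed
manifolds of any degree the bound is $c/(\log n)^3$.

The constant $1/2$ comes from a geometric theorem that holds in every dimension:
the Duncan--Howie inequality for free groups remains exactly true in a
negatively curved manifold whose short loops are confined to widely separated
convex sets.
\end{abstract}

\maketitle

\section{Introduction}

In an arithmetic hyperbolic manifold, the length of a closed geodesic is the
logarithm of an algebraic integer. Lehmer's conjecture would imply that these
lengths are bounded away from $0$, but this is unknown even for surfaces.
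Topology offers a second way to measure a closed geodesic, by asking how much
genus a surface needs in order to bound a multiple of it.

The resulting invariant is {\em stable commutator length}. For an element $a$ of
a group, $\cl(a)$ is the least number of commutators with product $a$, and
$\scl(a)$ is the growth rate of $\cl(a^m)$ in $m$. Calegari \cite{Calegari}
showed that in a hyperbolic $n$-manifold small $\scl$ forces small length, and
that in a closed hyperbolic manifold the first accumulation point of $\scl$ lies
between $1/12$ and $1/2$. He also showed that Dehn surgery produces geodesics
with arbitrarily small $\scl$. Motivated by Lehmer's conjecture, he proposed
that arithmetic manifolds contain no such geodesics.

\begin{conj}[Calegari \cite{Calegari}, \S~5.3]
In each dimension $n$ there is $C(n)>0$ such that $\scl(a)\ge C(n)$ whenever $a$
is a nontrivial, non-parabolic element of the fundamental group of an arithmetic
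hyperbolic $n$-manifold.
\end{conj}

We prove this conjecture. In a fixed dimension, the difficulty lies with fields
of definition of large degree, where short geodesics cannot at present be ruled
out. In this range we find the {\em exact} bottom of the spectrum. It is $1/2$,
as in a free group, whether or not short geodesics exist.

\vskip 12pt

We now describe the sections in order. The letters $c$ and $C$ denote positive
absolute constants, which may change from line to line.

Section \S~\ref{scl_section} fixes notation. Section \S~\ref{surface_section}
describes how a surface in a negatively curved manifold breaks into thin bands,
and gives two estimates from \cite{Calegari} in the form that we need.

\vskip 12pt

Section \S~\ref{gap_section} contains the main geometric argument. Let $X$ be a
complete simply connected manifold of curvature at most $-1$, and let $\Gamma$
be a torsion-free discrete group of isometries of $X$.

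\begin{thmA}[Sharp gap]
Let $\B$ be a $\Gamma$-invariant, possibly empty, family of closed convex subsets
of $X$. Suppose that distinct members of $\B$ are at least $1000$ apart, and that
each nontrivial element of $\Gamma$ moves each point outside $\bigcup\B$ by at
least $1000$. If $a\in\Gamma$ is loxodromic and preserves no member of $\B$, then
$\cl(a^m)\ge (m+1)/2$ for all $m\ge 1$. In particular $\scl(a)\ge 1/2$.
\end{thmA}

The theorem has no error term and does not depend on the dimension. Its proof
cuts a surface along short arcs and gives each piece an integer winding number.
Negative curvature estimates this number only coarsely, but since it is an
integer the coarse estimate gives an exact conclusion.

\vskip 12pt

Section \S~\ref{arithmetic_section} treats arithmetic manifolds. We write $d$ for
the degree of the field of definition. The arithmetic Margulis lemma of
Fr\k{a}czyk--Hurtado--Raimbault \cite{FHR} gives a Margulis number proportional
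to $d$. We need to know how the factor depends on $n$, so we give a direct proof
in our setting.

\begin{thmB}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of degree $d$. If
$\mu=c\,d/(n^2\log n)$ is at least $1$, then $\mu$ is a Margulis number for $M$.
\end{thmB}

The next two theorems are the main results.

\begin{thmC}[Arithmetic gap]
Let $M$ be an arithmetic hyperbolic $n$-manifold of degree
$d\ge Cn^2(\log n)^2$. Then every nontrivial $a\in\pi_1(M)$ satisfies
$$\cl(a^m)\ge \frac{m+1}2 \quad (m\ge 1), \qquad\qquad \scl(a)\ge \frac 1 2 .$$
Every nontrivial commutator has $\scl$ exactly $1/2$.
\end{thmC}

\begin{thmD}[Calegari's conjecture]
The conjecture holds for every $n\ge 2$. For closed manifolds one may take
$C(n)=c/(\log n)^3$.
\end{thmD}

The bare positivity of $C(n)$ can also be obtained by combining \cite{FHR} with
Dobrowolski's theorem and the estimates of \cite{Calegari}, although we have not
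seen this recorded. That route gives neither the constant $1/2$ nor the stated
dependence on $n$. We are not able to remove the factor $(\log n)^3$; see
Problem~\ref{uniform_problem}.

The bound $1/2$ was known for free groups \cite{Duncan_Howie}, for elements of
torsion-free free products that are not conjugate into a factor
\cite{Chen,Ivanov_Klyachko}, for right-angled Artin groups \cite{Heuer}, and for
certain graphs of groups \cite{Chen_Heuer}; see also \cite{Marchand}. These
results use an action on a tree or a cube complex. Calegari--Fujiwara
\cite{Calegari_Fujiwara} give a gap in each hyperbolic group, with a constant
that depends on the group, and Chen--Heuer \cite{Chen_Heuer_orbifolds} give a
uniform gap for $2$-orbifolds. The arithmetic Margulis lemma has recently been
used in place of Lehmer's conjecture in a finiteness theorem for arithmetic
surface bundles \cite{CLM}.

\vskip 12pt

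Finally, \S~\ref{other_section} extends the results to the other symmetric spaces
of rank one.

\subsection{Acknowledgments}
Several ideas below are borrowed. The winding number in \S~\ref{gap_section} is a
continuous version of the count of ascents in Chen's proof for free products
\cite{Chen,Chen_Heuer}, and torsion-freeness enters as it does there. The bands
in \S~\ref{surface_section} are a version of Thurston's horocyclic foliation.
Lemmas~\ref{tube_lemma} and~\ref{length_lemma} follow Calegari \cite{Calegari}.
The proof of Theorem~B uses an algebraic integer that is small at the compact
places, as in the proof by Chen--Hurtado--Lee \cite{CHL} of Breuillard's height
gap \cite{Breuillard}. The Vandermonde estimate in that proof is a standard
device, which we know from work of Mignotte.

\section{Stable commutator length}\label{scl_section}

\subsection{Definition}

A general reference is \cite{scl}.

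\begin{definition}
For $a$ in a group $G$, let $\cl(a)$ be the least $g$ such that $a$ is a product
of $g$ commutators, or $\infty$ if there is no such $g$. Put
$\scl(a)=\liminf_{m\to\infty}\cl(a^m)/m$.
\end{definition}

One has $\scl(a^m)=m\,\scl(a)$ for $m\ge 1$.

\begin{example}[Commutators]\label{commutator_example}
In any group, $\cl([x,y]^m)\le\lfloor m/2\rfloor+1$ by Culler's identities
\cite{Culler}. So $\scl([x,y])\le 1/2$, and no nonabelian group has a gap larger
than $1/2$.
\end{example}

\subsection{Spanning surfaces}

Let $X$ and $\Gamma$ be as in the introduction, and put $M=X/\Gamma$. Write
$\ell(a)$ for the translation length of $a$. The stabilizer of the axis of a
loxodromic element is infinite cyclic and acts on the axis by translations. We
call the element {\em primitive} if it generates this stabilizer.

Fix a primitive $a$ and put $\ell=\ell(a)$. We regard the closed geodesic
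$\gamma$ of $a$ as an oriented circle of length $\ell$, mapped to $M$. The
$\Gamma$-translates of the axis of $a$ are called {\em lines}. Each line is
oriented and covers $\gamma$.

If $\cl(a^m)=g<\infty$, there is a connected oriented surface $S$ of genus $g$
with one boundary component, and a map $f:S\to M$ that restricts to the $m$-fold
covering $\partial S\to\gamma$. We call $S$ a {\em spanning surface}. It has
$-\chi(S)=2g-1$.

The {\em span} of an arc mapped to $M$ is the distance between the endpoints of a
lift to $X$. A lift of a proper arc of $S$ begins on one line and ends on
another. The arc is {\em trivial} if these two lines coincide.

\begin{definition}
A number $\mu>0$ is a {\em Margulis number} for $M$ if any two nontrivial
elements of $\Gamma$ that move a common point by at most $\mu$ have the same
fixed points at infinity.
\end{definition}

We use this notion only for pinched negative curvature. There the Margulis lemma
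gives a Margulis number depending only on the dimension and the pinching
\cite{BGS}. Recall also that an element of $\Gamma$ that shares a fixed point at
infinity with a loxodromic element preserves its axis.

\section{Surfaces in negative curvature}\label{surface_section}

\subsection{Thin triangles}

A geodesic triangle has three {\em internal points}, one on each side, such that
the two adjacent to any vertex are equidistant from it. Suppose we move a
distance $s$ towards a vertex from both adjacent internal points. We call the
segment joining the resulting points a {\em chord}.

In $\H^2$ the internal points are at distance $\delta$ from one another, where
$\sinh(\delta/2)\le 1/2$. The formula for an isosceles triangle then shows that
the chord has length at most $e^{-s}$. By comparison the same holds in $X$. In
particular, each side of a geodesic quadrilateral lies within $2$ of the union of
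the other three.

Let $B$ be a closed convex set, with closed $r$-neighborhood $N_r(B)$. The
distance to $B$ is convex along geodesics, and it is never a positive constant on
a geodesic segment. Dropping perpendiculars to $B$ gives the following.

\begin{lemma}\label{convex_lemma}
If a geodesic segment has both endpoints in $N_r(B)$, then its points at distance
more than $r+2$ from both endpoints lie in $N_2(B)$.
\end{lemma}

\subsection{Bands}

Let $P$ be a compact connected oriented surface with $V$ {\em vertices} on its
boundary. We require at least one vertex on each boundary circle, and at least
three if $P$ is a disk. Suppose a map $P\to M$ sends each side to a geodesic
segment, possibly constant. We measure $\partial P$ by the length of its image.

\begin{lemma}\label{band_lemma}
Put $F=V-2\chi(P)$. Up to measure zero, $\partial P$ is a union of at most $3F+V$
disjoint open intervals, each contained in a side. Each point $x$ of these
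intervals is joined to a point $x'\in\partial P$ by a properly embedded arc,
called its {\em leaf}, with the following properties.
\begin{enumerate}
\item The map $x\mapsto x'$ is injective. As $x$ moves through one interval, the
leaf varies continuously, and $x'$ moves at the same speed along a single side,
in the opposite direction.
\item The points whose leaves have span greater than $2$ have measure at most
$3F$.
\end{enumerate}
\end{lemma}
\begin{proof}
Triangulate $P$ with the given vertices; there are $F$ triangles. Homotope the
map so that all edges are geodesic. Fill each corner of each triangle with a band
of parallel arcs, one for each chord. These bands match by arclength along the
edges. The leaf of $x$ is obtained by following them from $x$.

Remove from $\partial P$ the vertices, and the points whose leaves enter some
triangle at an internal point. There are at most $3F$ points of the second kind.
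The leaves from any remaining interval stay parallel. They return to $\partial P$,
since otherwise they would cross some edge, in one direction, in infinitely many
disjoint intervals of equal length. They return with the opposite direction
because $P$ is oriented. This proves (1).

The span of a leaf is at most the sum of the lengths of its chords. The chord
lengths in a corner integrate to at most $\int_0^\infty e^{-s}ds=1$, and each
leaf has two ends. So the integral of the span over $\partial P$ is at most $6F$,
which gives (2).
\end{proof}

\begin{remark}\label{trivial_remark}
Suppose that on one of the intervals both $x$ and $x'$ lie on sides that run
forwards along $\gamma$, and that the leaves are trivial. Then the lifted
endpoints move in opposite directions along one line. So the leaves of span at
most $2$ have measure at most $2$ in that interval.
\end{remark}

\subsection{Two inequalities}

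\begin{lemma}[Tube inequality]\label{tube_lemma}
Let $a$ be primitive, and suppose that distinct lines are at least $2T$ apart.
Then $m\ell\sinh T\le 4\pi\,\cl(a^m)$ for all $m\ge 1$.
\end{lemma}
\begin{proof}
On the open tube of radius $T$ about $\gamma$, let $r$ be the distance to
$\gamma$ and let $\theta$ be the arclength coordinate of the nearest point. By
comparison, $|d\theta|\le 1/\cosh r$. Choose a smooth function $\phi(r)$ that is
constant near $0$, vanishes near $T$, and has $|\phi'|\le\cosh r$. We can take
$\phi(0)$ arbitrarily close to $\sinh T$. The form $\phi(r)\,d\theta$ extends by
zero to $M$, and its exterior derivative has norm at most $1$.

A spanning surface of genus $g$ is homotopic to a union of $4g-1$ straight
triangles, each of area at most $\pi$. Now apply Stokes' theorem.
\end{proof}

\begin{lemma}[Length inequality]\label{length_lemma}
If $\mu\le 1$ is a Margulis number for $M$, then every loxodromic $a$ satisfies
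$$\scl(a)\ge\frac{\ell(a)}{24\,\bigl(\ell(a)+\log(1/\mu)+8\bigr)}.$$
\end{lemma}
\begin{proof}
We may assume that $a$ is primitive. Apply Lemma~\ref{band_lemma} to a spanning
surface with one vertex, so that $F=4g-1$. Let $s$ be the largest measure, within
a single interval, of the nontrivial leaves of span at most $2$. By
Remark~\ref{trivial_remark},
$$m\ell\le 3F+(3F+1)(s+2)\le 12g(s+3).$$
It therefore suffices to show that $s<2\ell+2\log(1/\mu)+12$.

Suppose not. By convexity there are distinct lines $l,l'$, parameterized by
arclength, with $d(l(t),l'(-t))\le 2$ for $|t|\le s/2$. Cut this quadrilateral
along a diagonal and use the chord estimate in both triangles. After shifting the
parameter of $l'$ by at most $2$, we get
$$d(l(t),l'(-t))\le 2e^{|t|-s/2+4}\le \mu/2 \qquad\text{for } |t|\le\ell .$$
Let $b$ and $b'$ be the conjugates of $a$ that translate $l$ and $l'$ forwards.
Then $h=bb'$ and $b^{-1}hb=b'b$ both move $l(0)$ by at most $\mu$. If $h\ne 1$,
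then $b$ preserves the fixed set of $h$ at infinity, so $h$ preserves $l$. The
same is true if $h=1$. Hence $b'=b^{-1}h$ preserves $l$, which contradicts
$l'\ne l$.
\end{proof}

\section{Winding numbers and the sharp gap}\label{gap_section}

\begin{thmA}[Sharp gap]
Let $\B$ be a $\Gamma$-invariant, possibly empty, family of closed convex subsets
of $X$. Suppose that distinct members of $\B$ are at least $1000$ apart, and that
each nontrivial element of $\Gamma$ moves each point outside $\bigcup\B$ by at
least $1000$. If $a\in\Gamma$ is loxodromic and preserves no member of $\B$, then
$\cl(a^m)\ge (m+1)/2$ for all $m\ge 1$. In particular $\scl(a)\ge 1/2$.
\end{thmA}

The proof occupies \S~\ref{rung_subsection}--\S~\ref{end_subsection}. We may
assume that $a$ is primitive. Let $S$ be a spanning surface for $a^m$. We must
show that $-\chi(S)\ge m$.

Let $\rho$ be the distance to $\bigcup\B$, with $\rho=\infty$ if $\B$ is empty.
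It descends to $M$, and so it is defined on $\gamma$ and on $\partial S$. For a
segment of $\gamma$, of $\partial S$ or of a line, let $\nu$ denote the length of
the part where $\rho\ge 16$.

A segment joining $N_{16}(B)$ to $N_{16}(B')$, for distinct $B,B'\in\B$, has
$\nu\ge 968$. It follows that
\begin{equation}\label{total_mass}
\nu(\gamma)\ge 968 .
\end{equation}
Indeed, if the axis of $a$ meets $N_{16}(B)$ at $x$, then $[x,ax]$ is such a
segment. If it meets no $N_{16}(B)$, then $\nu(\gamma)=\ell\ge 1000$.

\subsection{Rungs}\label{rung_subsection}

\begin{definition}
A {\em rung} is a nontrivial properly embedded arc in $S$, of span at most $2$,
whose endpoints both have $\rho\ge 3$.
\end{definition}

Choose disjoint rungs one at a time. Require each new rung to have at least one
endpoint at distance at least $1$, along $\partial S$, from all earlier
endpoints. This process stops. We obtain $E\ge 0$ {\em chosen} rungs with the
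following property.

\begin{itemize}
\item[$(*)$] If a rung is disjoint from the chosen rungs, then each of its
endpoints is within distance less than $1$, along $\partial S$, of an endpoint of
a chosen rung.
\end{itemize}

Homotope $f$, relative to $\partial S$, so that the chosen rungs map to geodesic
segments. Cut $S$ along them into {\em pieces}. The oriented boundary of a piece
consists of {\em arcs}, which come from $\partial S$, and {\em crossings}, which
are copies of rungs. Each chosen rung gives two crossings, with opposite
orientations.

Lift a crossing to $X$. It runs from a point $p$ of a line $l$ to a point $p'$ of
a different line $l'$. Let $p^-$ be the last point of $l$, at or before $p$, with
the same image in $\gamma$ as $p'$. There is a unique $h\in\Gamma$ with
$$hl=l',\qquad hp^-=p' .$$
We call $\beta=[p^-,p]$ the {\em return segment} of the crossing. The element $h$
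is nontrivial, and it moves $p^-$ by at most $|\beta|+2$. Since
$\rho(p^-)\ge 3$, we have
\begin{equation}\label{long_return}
|\beta|\ge 998 .
\end{equation}
In particular, the endpoints of a rung have different images in $\gamma$. So the
return segments of its two crossings together go exactly once around $\gamma$.

\subsection{The winding number}

Let $P$ be a piece. Take the sum of the return segments of its crossings, minus
the sum of its arcs, as a $1$-chain in the circle $\gamma$. This chain is a
cycle, so it equals $\omega(P)\gamma$ for an integer $\omega(P)$.

Summing over the pieces gives $\sum\omega(P)=E-m$. Also
$\chi(S)=\sum\chi(P)-E$. Therefore
$$-\chi(S)-m=\sum_P\bigl(\omega(P)-\chi(P)\bigr),$$
and it is enough to prove that $\omega(P)\ge\chi(P)$ for each piece.

Fix a piece $P$. Write $\omega=\omega(P)$ and $\chi=\chi(P)$, and let $L$ be the
total $\nu$-length of the arcs of $P$. By the definition of $\omega$,
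\begin{equation}\label{balance}
\omega\,\nu(\gamma)=\sum_{\text{crossings of }P}\nu(\beta)\;-\;L .
\end{equation}

\subsection{Heavy and light crossings}

Call a crossing {\em heavy} if $\nu(\beta)\ge 400$, and {\em light} otherwise.
Call it {\em deep} if it is light and $\rho(p)\le 10$. Along a deep crossing we
have $\rho\le 12$. Let $H$ be the number of heavy crossings of $P$, and let $K$
be the number of crossings of $P$ that are not deep.

\begin{lemma}\label{light_lemma}
For a light crossing there is $B\in\B$ such that $\beta\subset N_{416}(B)$, the
midpoint of $\beta$ lies in $N_2(B)$, and $hB=B$.
\end{lemma}
\begin{proof}
Every subsegment of $\beta$ of length $400$ contains a point with $\rho<16$. By
\eqref{long_return}, $\rho<416$ on all of $\beta$. Since $\beta$ is connected, it
lies in a single $N_{416}(B)$. Its midpoint lies in $N_2(B)$ by
Lemma~\ref{convex_lemma}. Finally, $p'=hp^-$ lies in both $N_{418}(B)$ and
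$N_{416}(hB)$, so $hB=B$.
\end{proof}

\begin{lemma}\label{slide_lemma}
$K\le 3H$.
\end{lemma}
\begin{proof}
Consider a light crossing with $\rho(p)>10$. We show that the preceding or the
following crossing on $\partial P$ is heavy. Let $B$ be given by
Lemma~\ref{light_lemma}, let $e$ be the midpoint of $\beta$, and put $e'=he$.
Thus $e$ lies before $p$ on $l$, the point $e'$ lies after $p'$ on $l'$, and
$[e,e']\subset N_2(B)$.

Let $q\in[e,p]$ be the point at distance $5$ from $p$. Since $\rho(q)>5$, it is
farther than $2$ from $[e,e']$. It is also farther than $2$ from $[p,p']$. So it
is within $2$ of a point $q'\in[p',e']$. We have $1\le d(p',q')\le 9$ and
$\rho(q')>3$.

Suppose both arcs adjacent to the crossing have length at least $20$. Then we can
slide the crossing into $P$ to get a rung from $q$ to $q'$. This contradicts
$(*)$, so one of the two arcs is shorter than $20$.

Suppose it is the arc following $p'$. The return segment of the next crossing
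lifts to a segment of $l'$, of length at least $998$, that ends less than $20$
after $p'$. This segment contains $p'$, and its midpoint lies before $p'$. If
that crossing were light, the midpoint would lie in $N_2(B)$, by
Lemma~\ref{light_lemma} and the separation of $\B$. Since $e'\in N_2(B)$,
convexity would give $\rho(p')\le 2$, which is false. So the next crossing is
heavy.

If the short arc is the one preceding $p$, the argument is symmetric. The return
segment of the previous crossing then lifts to a segment of $l$ that begins less
than $20$ before $p$. If that crossing were light, $p$ would lie between $e$ and
another point of $N_2(B)$.

Each heavy crossing has at most two neighbors, so $K\le H+2H$.
\end{proof}

\subsection{The length of the boundary}

A piece may have any number of deep crossings, and these contribute nothing to
\eqref{balance}. So we need a bound on $L$ that does not count them.

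\begin{lemma}\label{boundary_lemma}
$L\le 96K+88-58\chi$.
\end{lemma}
\begin{proof}
Take as vertices the $2K$ endpoints of the crossings that are not deep, together
with the interior points of arcs at which $\rho=13$. Call the latter {\em level
vertices}. There are finitely many of them. The vertices cut $\partial P$ into
sides of three kinds:
\begin{itemize}
\item crossings that are not deep;
\item {\em outer} sides, which are subarcs with $\rho>13$ in their interiors;
\item {\em inner} sides, which are made of subarcs and deep crossings, and on
which $\rho\le 13$.
\end{itemize}
A boundary circle with no vertex is counted as an outer or an inner side.

By convexity, each level vertex is an endpoint of an outer side. At most $2K$
outer sides have an endpoint on a crossing. An outer side with level vertices at
both ends lifts to a segment from $N_{13}(B)$ to $N_{13}(B')$. Here $B\ne B'$ by
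convexity, so this side has $\nu\ge 968$. Hence there are at most $2K+L/484$
level vertices.

The piece has at most $2-\chi$ boundary circles. So by adding at most $4-\chi$
further vertices on the arcs, we can meet the requirements of
Lemma~\ref{band_lemma}. These new vertices subdivide inner and outer sides. We
now have
$$V\le 4K+L/484+4-\chi .$$
Each inner side lifts into one convex set $N_{13}(B)$. Homotope it, relative to
its endpoints, to a geodesic segment. We still have $\rho\le 13$ on it.

Apply Lemma~\ref{band_lemma}. Let $x$ be a point on an arc with $\rho(x)\ge 16$,
so that $x$ lies on an outer side. If its leaf has span at most $2$, then
$\rho(x')\ge 14$, so $x'$ is not on an inner side. Almost every such $x$
therefore falls into one of four cases.
\begin{enumerate}
\item The leaf has span greater than $2$. These points have measure at most $3F$.
\item The point $x'$ is on a crossing that is not deep. These points have measure
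at most $2K$.
\item The leaf has span at most $2$, ends on an outer side, and is trivial. By
Remark~\ref{trivial_remark}, these points have measure at most $2(3F+V)$.
\item The leaf has span at most $2$, ends on an outer side, and is nontrivial.
Then it is a rung disjoint from the chosen ones. By $(*)$, the point $x$ is
within $1$ of an end of its arc. That end has $\rho>15$, so the crossing there is
not deep. These points have measure at most $2K$.
\end{enumerate}
Adding these bounds and using $F=V-2\chi$ gives
$$L\le 11V-18\chi+4K\le 48K+44-29\chi+L/44 ,$$
and the lemma follows.
\end{proof}

\subsection{Proof of Theorem A}\label{end_subsection}

Equation \eqref{balance} and Lemmas~\ref{slide_lemma} and~\ref{boundary_lemma}
give
$$\omega\,\nu(\gamma)\ge 400H-(288H+88-58\chi)=112H-88+58\chi .$$
There are three cases.

\vskip 12pt

{\noindent \bf Case i:} $\chi\le 0$. By \eqref{total_mass},
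$\omega\ge(58\chi-88)/968>\chi-1$. Since $\omega$ is an integer, $\omega\ge\chi$.

\vskip 12pt

{\noindent \bf Case ii:} $P$ is a disk and $H\ge 1$. Then
$\omega\,\nu(\gamma)>0$, so $\omega\ge 1=\chi$.

\vskip 12pt

{\noindent \bf Case iii:} $P$ is a disk and $H=0$. We show that this case does
not occur.

Here $K=0$, so every crossing is deep and $L\le 30$. The count in the proof of
Lemma~\ref{boundary_lemma} shows that there are no level vertices. There is at
least one crossing, since otherwise $S$ would be a disk and $a^m=1$. So
$\rho<13$ on all of $\partial P$, and $\partial P$ lifts to a closed loop in a
single $N_{13}(B)$.

Let the crossings of this loop run from $p_i\in l_{i-1}$ to $p_i'\in l_i$ for
$1\le i\le j$, where $l_j=l_0$. Let $h_i$ be the associated elements, so that
$h_il_{i-1}=l_i$ and $h_ip_i^-=p_i'$. Each $h_i$ preserves $B$, by
Lemma~\ref{light_lemma}. Put
$$w_0=1,\qquad w_i=h_i\cdots h_1,\qquad v_i=w_{i-1}^{-1}h_iw_{i-1},$$
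so that $w_j=v_1\cdots v_j$.

The set $I=l_0\cap N_{13}(B)$ is an interval. It is bounded, since otherwise the
conjugate of $a$ with axis $l_0$ would preserve $B$. Write $I=[x_-,x_+]$. The
points
$$q_i^-=w_{i-1}^{-1}p_i^-,\qquad q_i=w_{i-1}^{-1}p_i$$
lie in $I$ and have $\rho\ge 3$. By Lemma~\ref{convex_lemma}, each is within $15$
of an end of $I$. Since $q_i$ is at least $998$ beyond $q_i^-$, the point $q_i^-$
is within $15$ of $x_-$ and the point $q_i$ is within $15$ of $x_+$. Moreover
$d(v_iq_i^-,q_i)\le 2$. Hence
$$d(v_ix_-,x_+)\le 32\qquad\text{for every } i .$$
Thus $v_1^{-1}v_i$ moves $x_-$ by at most $64$. As $\rho(x_-)=13$, it follows
that $v_i=v_1$ for all $i$, and so $w_j=v_1^{\,j}$.

The element $w_j$ preserves both $l_0$ and $B$. So it preserves $I$, fixes the
midpoint of $I$, and is trivial. Since $\Gamma$ is torsion-free, $h_1=v_1=1$.
This contradicts $l_1\ne l_0$.

\vskip 12pt

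Thus $\omega(P)\ge\chi(P)$ for every piece. Therefore
$2\,\cl(a^m)-1=-\chi(S)\ge m$. \qed

\subsection{Large Margulis numbers}

\begin{corollary}\label{criterion}
Let $M$ be closed, with curvature at most $-1$. Let $s\le 1$ be a lower bound for
the lengths of its closed geodesics. If $5000+2\log(1/s)$ is a Margulis number
for $M$, then $\cl(a^m)\ge(m+1)/2$ for every nontrivial $a$ and every $m\ge 1$.
\end{corollary}
\begin{proof}
Put $T=1000+\log(2000/s)$. Let $\B$ consist of the closed $T$-neighborhoods of
the axes of the nontrivial elements with $\ell<1000$.

Suppose two distinct such axes are at distance $D$. The corresponding elements
move a point halfway between the axes by at most $D+1000$. Hence
$D\ge 4000+2\log(1/s)\ge 2T+1000$, and the members of $\B$ are at least $1000$
apart.

Next suppose that $h\ne 1$ moves a point $x$ by less than $1000$. Then its axis
$A$ is one of those above. If $d(x,A)>T$, the projection of $[x,hx]$ to $A$ has
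length less than $1000/\cosh(T-1000)\le s$. This is impossible, so
$x\in\bigcup\B$.

Theorem~A now applies to every nontrivial element that preserves no member of
$\B$. Any other nontrivial element is a positive power of a primitive element $a$
to which Lemma~\ref{tube_lemma} applies with radius $T$. Since
$s\sinh T>4\pi$, that lemma gives $\cl(a^m)>m$.
\end{proof}

\section{Arithmetic manifolds}\label{arithmetic_section}

\subsection{Galois conjugates}

Let $M=\H^n/\Gamma$ be arithmetic, and let $\Gamma^+\subset SO_0(n,1)$ be the
orientation-preserving subgroup. We use the following standard facts; see
\cite{Margulis} and the survey \cite{Belolipetsky}.

There are a number field $k\subset\C$, called the {\em field of definition}, and
an adjoint absolutely simple $k$-group $\G$. At the given place of $k$, the
points of $\G$ have identity component $SO_0(n,1)$. At every other archimedean
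place they form a compact group. The given place is real, except that it is
complex when $n=3$. The group $\Gamma^+$ lies in $\G(k)$ and is commensurable
with $\G(\mathcal O_k)$. After conjugation, its matrices in $SO_0(n,1)$ have
algebraic entries. The {\em degree} of $M$ is $d=[k:\Q]$. If $M$ is not closed,
then $d\le 2$.

Put $N=n+1$. A loxodromic element $w$ has two simple eigenvalues
$e^{\pm\ell(w)}$, whose eigenvectors are null. Its other eigenvalues have modulus
$1$. Let $K\subset\C$ be a finite Galois extension of $\Q$ that contains $k$ and
the entries of $\Gamma^+$.

\begin{lemma}\label{galois_lemma}
Let $w\in\Gamma^+$ and $\sigma\in\textnormal{Gal}(K/\Q)$.
\begin{enumerate}
\item The eigenvalues of $w$ are algebraic units.
\item The eigenvalues of $w^\sigma$ have modulus between $e^{-\ell(w)}$ and
$e^{\ell(w)}$.
\item For all but a proportion $4/d$ of the $\sigma$, the group
$(\Gamma^+)^\sigma$ preserves a positive definite Hermitian form. If $n\ne 3$,
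this holds whenever $\sigma$ is nontrivial on $k$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P_w\in\mathcal O_k[x]$ be the characteristic polynomial of $w$ in the
adjoint representation of $\G$. The eigenvalues of $\wedge^2w$ are the roots of
$P_w$, together with those of $\overline{P_w}$ when $n=3$. They are units, as one
sees by applying this to $w^{-1}$ too. If $\xi_1,\xi_2,\xi_3$ are three of the
$N\ge 3$ eigenvalues of $w$, then
$\xi_1^2=(\xi_1\xi_2)(\xi_1\xi_3)/(\xi_2\xi_3)$. This gives (1).

The matrix $w^\sigma$ is complex orthogonal, so its spectrum is closed under
inversion. Its spectral radius is therefore at most that of $\wedge^2w^\sigma$.
The conjugate of $P_w$ under an embedding of $k$ is $P_w$ or $\overline{P_w}$ if
the embedding belongs to the given place. Otherwise all its roots have modulus
$1$. This gives (2).

It also shows that, for the $\sigma$ described in (3), all traces in
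$(\Gamma^+)^\sigma$ have modulus at most $N$. This group is irreducible on
$\C^N$, by Borel density, so it spans the matrix algebra. Since its traces are
bounded, the group is bounded, and (3) follows.
\end{proof}

Dobrowolski's theorem \cite{Dobrowolski} says the following. If a nonzero
algebraic integer is not a root of unity and has degree at most $D$, where
$D\ge 16$, then the logarithm of its Mahler measure is at least
$c(\log\log D/\log D)^3$.

\begin{lemma}\label{systole_lemma}
Every closed geodesic in $M$ has length at least $c(\log\log D/\log D)^3$, where
$D=28nd$.
\end{lemma}
\begin{proof}
After squaring, we may assume that the geodesic comes from $w\in\Gamma^+$. Put
$\lambda=e^{\ell(w)}$.

If $n\le 7$, take a root of $P_w$ of modulus $\lambda$. It has degree at most
$28d$ and Mahler measure at most $\lambda^{56}$.

If $n\ge 8$, consider $\tr(w^2)$. It is the difference of the characters of
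$\textnormal{Sym}^2\C^N$ and $\wedge^2\C^N$. These are characters of the adjoint
group, and they are invariant under its diagram automorphisms, since there is no
triality. So they take values in $k$ on $\G(k)$. Applying this to all powers of
$w$ shows that the characteristic polynomial of $w^2$ lies in $k[x]$. By
Lemma~\ref{galois_lemma}, the algebraic integer $\lambda^2$ has degree at most
$Nd$ and Mahler measure $\lambda^2$.

In both cases the bound follows from Dobrowolski's theorem.
\end{proof}

\subsection{Margulis numbers}

\begin{thmB}
Let $M$ be a closed arithmetic hyperbolic $n$-manifold of degree $d$. If
$\mu=c\,d/(n^2\log n)$ is at least $1$, then $\mu$ is a Margulis number for $M$.
\end{thmB}
\begin{proof}
Suppose not. After squaring, we have loxodromic elements $a,b\in\Gamma^+$ that
move a common point by at most $2\mu$, and whose axes have no common endpoint.
Enlarge $K$ to contain their eigenvalues. Let $\mathbb E$ denote the average over
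$\sigma\in\textnormal{Gal}(K/\Q)$, and let $U$ be the set of $\sigma$ for which
$(\Gamma^+)^\sigma$ is unitary. We use the fact that
$\mathbb E\log|z^\sigma|\ge 0$ for every nonzero algebraic integer $z\in K$.

Let $\Pi_\pm$ be the spectral projections of $a$ for the eigenvalues
$e^{\pm\ell(a)}$, and let $\Pi'$ be that of $b$ for $e^{\ell(b)}$. Put
$t_\pm=\tr(\Pi_\pm\Pi')$. Write $u_\pm$ and $u'_\pm$ for the null eigenvectors of
$a$ and $b$. Then
$$t_\pm=\frac{\langle u_\mp,u'_+\rangle\,\langle u'_-,u_\pm\rangle}
{\langle u_+,u_-\rangle\,\langle u'_+,u'_-\rangle}\ne 0,$$
because distinct null lines in Lorentz space are never orthogonal.

For $\sigma\in U$, the conjugates of $\Pi_+,\Pi_-,\Pi'$ are orthogonal
projections onto complex lines, and the first two lines are perpendicular. So
$t_\pm^\sigma\ge 0$ and $t_+^\sigma+t_-^\sigma\le 1$. Thus
\begin{equation}\label{gain}
|(t_+t_-)^\sigma|\le 1/4\qquad(\sigma\in U).
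\end{equation}

Next we clear denominators. The projection for a simple eigenvalue $\lambda$ of
$a$ is
$$\prod_{\xi\ne\lambda}\frac{a/\lambda-\xi/\lambda}{1-\xi/\lambda},$$
where $\xi$ runs over the other eigenvalues, with multiplicity. The same holds
for $b$. It follows that
$$Z=t_+t_-\prod_\alpha(1-\alpha)$$
is a nonzero algebraic integer, where $\alpha$ runs over a list of $4(N-1)$
ratios $\xi/\lambda$. Each $\alpha$ is a unit with $|\alpha|\ne 1$, so it is not
a root of unity, and $|\alpha^\sigma|\le e^{4\mu}$ for all $\sigma$.

Expand $Z$ in terms of the traces $\tr(a^ib^j)$ with $0\le i,j<N$. By
Lemma~\ref{galois_lemma}(2), we get $\log|Z^\sigma|\le CN\mu$ for all $\sigma$.
Use this bound outside $U$, and use \eqref{gain} on $U$. This gives
\begin{equation}\label{average}
\Bigl(1-\frac 4 d\Bigr)\log 4\le
\sum_\alpha\mathbb E\bigl[1_U\log|1-\alpha^\sigma|\bigr]+\frac{CN\mu}{d}.
\end{equation}

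It remains to bound the terms of the sum. For an integer $J\ge 2$, the number
$$Y=\prod_{0\le i<j<J}\frac{\alpha^j-\alpha^i}{\alpha-1}$$
is a nonzero algebraic integer. For $\sigma\in U$ we have $|\alpha^\sigma|=1$,
and Hadamard's inequality for the Vandermonde determinant gives
$$\log|Y^\sigma|\le\frac J2\log J-\binom J2\log|1-\alpha^\sigma| .$$
For every $\sigma$, each factor of $Y^\sigma$ has modulus at most $Je^{4J\mu}$.
Averaging and dividing by $\binom J2$, we obtain
$$\mathbb E\bigl[1_U\log|1-\alpha^\sigma|\bigr]\le
\frac{\log J}{J-1}+\frac 4 d(\log J+4J\mu).$$
So the right side of \eqref{average} is at most
$$\frac{4N\log J}{J-1}+\frac{CNJ\mu}{d}.$$
Take $J$ to be about $N\log N$ times a large absolute constant, so that the first
term is below $1/2$. If the constant $c$ in the statement is small, the second
term is also below $1/2$. Moreover $\mu\ge 1$ then forces $d\ge 16$, so the left
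side of \eqref{average} exceeds $1$. This is a contradiction.
\end{proof}

\subsection{The spectral gap}

\begin{thmC}[Arithmetic gap]
Let $M$ be an arithmetic hyperbolic $n$-manifold of degree
$d\ge Cn^2(\log n)^2$. Then every nontrivial $a\in\pi_1(M)$ satisfies
$$\cl(a^m)\ge \frac{m+1}2 \quad (m\ge 1), \qquad\qquad \scl(a)\ge \frac 1 2 .$$
Every nontrivial commutator has $\scl$ exactly $1/2$.
\end{thmC}
\begin{proof}
Since $d>2$, the manifold is closed. The Margulis number $\mu$ of Theorem~B is at
least $cC\log n$. By choosing $C$ large we may assume that $\mu$ is large and
that $\mu\ge\log n$.

The number $D$ in Lemma~\ref{systole_lemma} is at most a constant times
$\mu n^4$. So that lemma gives a lower bound $s\le 1$ for lengths with
$\log(1/s)=O(\log\mu)$. Hence $\mu\ge 5000+2\log(1/s)$, and
Corollary~\ref{criterion} applies. The last statement follows from
Example~\ref{commutator_example}.
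\end{proof}

In particular, the first accumulation point $\delta_\infty$ of \cite{Calegari}
equals $1/2$ for these manifolds, and no nontrivial class lies below it.

\begin{thmD}[Calegari's conjecture]
The conjecture holds for every $n\ge 2$. For closed manifolds one may take
$C(n)=c/(\log n)^3$.
\end{thmD}
\begin{proof}
By Theorem~C we may assume that $d<Cn^2(\log n)^2$. Then
Lemma~\ref{systole_lemma} shows that every closed geodesic has length at least
$$s_n=c\left(\frac{\log\log 16n}{\log 16n}\right)^3\le 1 .$$
Lemma~\ref{length_lemma}, with the Margulis constant of $\H^n$, now gives a
positive lower bound that depends only on $n$.

If $M$ is closed, no nontrivial element moves any point by less than $s_n$. So
$s_n/2$ is a Margulis number, and Lemma~\ref{length_lemma} gives
$$\scl(a)\ge\frac{s_n}{24\,(s_n+\log(2/s_n)+8)}\ge\frac{c}{(\log n)^3}.\qedhere$$
\end{proof}

\begin{example}
Theorem~C needs some condition on the degree. The reflection group of the regular
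right-angled pentagon is arithmetic, because it has finite index in the $(2,4,5)$
reflection group \cite{Takeuchi}. A proper $3$-coloring of the sides defines a
homomorphism onto $(\Z/2)^2$ with torsion-free kernel. The kernel is the
fundamental group of a closed surface with $\chi=-1$, so it has the presentation
$\langle x,y,z\mid [x,y]=z^2\rangle$. Here $\scl(z)\le 1/4$.
\end{example}

\begin{remark}
Short geodesics in arithmetic manifolds behave in the opposite way to the cores
of Dehn fillings. In the setting of Theorem~C, a primitive geodesic of length
$\ell\le 1$ has an embedded tube of radius $(\mu-1)/2$. Lemmas~\ref{tube_lemma}
and~\ref{systole_lemma} then show that, for fixed $n$, its stable commutator
length is at least exponentially large in $d$.
\end{remark}

If Lehmer's conjecture holds, then Lemma~\ref{systole_lemma} can be replaced by
an absolute lower bound, and the proof of Theorem~D gives an absolute constant
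for closed manifolds.

\begin{problem}\label{uniform_problem}
Without assuming Lehmer's conjecture, find a positive lower bound for $\scl$ that
holds in the closed arithmetic hyperbolic manifolds of all dimensions at once.
\end{problem}

\section{Stable commutator length in other rank one geometries}\label{other_section}

Sections \S~\ref{surface_section} and \S~\ref{gap_section} do not use constant
curvature. So the results extend to complex, quaternionic and octonionic
hyperbolic manifolds, although we no longer control the dependence on the
dimension.

\begin{thmE}
Let $X$ be a rank one symmetric space of noncompact type. There are constants
$C(X)>0$ and $d(X)$ with the following property. If $\Gamma$ is a torsion-free
arithmetic lattice in $\textnormal{Isom}(X)$, then $\scl(a)\ge C(X)$ for every
loxodromic $a\in\Gamma$. If the degree of $\Gamma$ is at least $d(X)$, then
$\scl(a)\ge 1/2$ for every nontrivial $a\in\Gamma$.
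\end{thmE}
\begin{proof}
Scale $X$ to have curvature at most $-1$. The squares of elements of $\Gamma$ lie
in the identity component of $\textnormal{Isom}(X)$.

The arithmetic Margulis lemma \cite{FHR} provides $\epsilon_X>0$ with the
following property. In an arithmetic lattice of degree $d$ in the identity
component, the elements that move a given point by at most $\epsilon_Xd$ generate
a virtually nilpotent group. Such a group is elementary, so $\epsilon_Xd/2$ is a
Margulis number for $X/\Gamma$.

The argument given for $n\le 7$ in Lemma~\ref{systole_lemma} uses only the
adjoint representation. It shows that closed geodesics have length at least
$c_X/(\log 3d)^3$, for some $c_X>0$. For large $d$ the quotient is closed and
Corollary~\ref{criterion} applies. For bounded $d$, use
Lemma~\ref{length_lemma}.
\end{proof}

\begin{example}[$Sp(n,1)$ and $F_4^{-20}$]
Every lattice in $Sp(n,1)$ with $n\ge 2$, and every lattice in $F_4^{-20}$, is
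arithmetic \cite{Corlette,Gromov_Schoen}. So in each of these geometries a single
positive constant bounds $\scl$ from below on all closed geodesics in all
manifolds of finite volume. In large degree the best bound is $1/2$. These groups
have property (T), so they act on no tree or CAT(0) cube complex without a fixed
point.
\end{example}

\end{document}
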